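\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\QQ{\mathbb{Q}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Absence of singular continuous spectrum]{The Absence of Singular Continuous Spectrum for Random Schr\"odinger Operators with Nonamenable Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47B80, 82B44, 58J50, 43A07}

\begin{abstract}
We prove that the Anderson model on a connected graph which is periodic under a nonamenable exact group almost surely has no singular continuous spectrum. This holds at all energies and for every strength of the disorder, provided the potentials have bounded densities. The theorem covers periodic graphs in hyperbolic spaces and in symmetric spaces of higher rank, Cayley graphs of nonamenable linear groups, and the product of $\mathbb{Z}^d$ with a tree. The proof uses neither negative curvature nor a geometric boundary. We also apply it to the Laplacian on $\HH^n$ and on other symmetric spaces, perturbed by a random potential acting through averages over small cells.
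\end{abstract}
\maketitle

\section{Introduction}

Let $\Delta\geq0$ be the Laplacian on the real hyperbolic space $\HH^n$, or on a graph with a similarly large symmetry group, and let $V$ be a real potential. We ask whether $\Delta+V$ can have singular continuous spectrum, that is, states which are neither bound states nor scattering states.

For decaying potentials, the classical tool is a resolvent estimate that is uniform up to the real axis. On $\RR^n$ such an estimate is due to Kenig-Ruiz-Sogge \cite{KRS}, and its spectral consequences were developed by Ionescu-Schlag \cite{IS}. On $\HH^n$ with $n\geq3$, Chen \cite{Chen} proved
\begin{equation}\label{eq:chen}
\sup_{z\notin\RR}\|(\Delta-z)^{-1}\|_{L^q(\HH^n)\to L^{q'}(\HH^n)}<\infty,\qquad \frac{2n}{n+2}\leq q<2 .
\end{equation}
The range reaches up to $2$ because of the Kunze-Stein phenomenon. Chen deduced that a potential which is small in some $L^p$, $n/2\leq p<\infty$, creates no eigenvalues. For real $V$, a Neumann series based on \eqref{eq:chen} excludes singular continuous spectrum as well.

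The missing endpoint $p=\infty$ contains all bounded stationary potentials, and there no deterministic theorem can be expected. Strong disorder produces pure point spectrum on any graph of bounded degree \cite{AM}. Where the eigenvalues fill an interval densely, a Baire generic change of one value of the potential creates singular continuous spectrum \cite{DMS,Gordon}. So the question has to be asked almost surely. We answer it with no smallness assumption.

Let $X$ be a connected, locally finite graph. Let a group $\Gamma$ act on it by automorphisms, freely on the vertices and with finitely many orbits. Given invariant conductances $c_{xy}=c_{yx}>0$, consider
\begin{equation}\label{eq:H}
(H_\omega u)(x)=\sum_{y\sim x}c_{xy}\big(u(x)-u(y)\big)+\omega_xu(x),\qquad u\in\ell^2(X).
\end{equation}
Throughout, the $\omega_x$ are independent real random variables, and $\omega_x$ has a bounded density $\varrho_x$ which depends only on the orbit of $x$.

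\begin{theorem}\label{thm:graph}
If $\Gamma$ is nonamenable and exact, then almost surely $H_\omega$ has no singular continuous spectrum.
\end{theorem}

Exactness, also called property A, is recalled in the appendix. It holds for all linear groups \cite{GHW}, hyperbolic groups and amenable groups, and it passes to products \cite[Chapter 5]{BrownOzawa}. Thus Theorem \ref{thm:graph} applies to every cocompactly periodic graph in a symmetric space of noncompact type, and to the Cayley graphs of $SL_n(\mathbb Z)$. It also applies to copies of the Anderson model on $\mathbb Z^d$ coupled, however weakly, along a regular tree of degree at least three. The phase diagram of these models has only two phases.

\begin{corollary}\label{cor:phases}
In the setting of Theorem \ref{thm:graph}, there is a nonrandom Borel set $\mathcal A\subset\RR$ such that almost surely $H_\omega$ is purely absolutely continuous on $\mathcal A$ and pure point on $\RR\setminus\mathcal A$.
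\end{corollary}

In particular, any proof that an interval contains no eigenvalues now shows that the spectrum there is purely absolutely continuous.

Let us compare this with earlier work. Jak\v si\'c-Last \cite{JL1,JL2} showed, on general graphs, that the singular spectrum is simple and avoids the essential support of the absolutely continuous spectrum. They left its type undecided. On regular trees, Klein \cite{Klein} obtained purely absolutely continuous spectrum at weak disorder. Aizenman-Warzel \cite{AW} found criteria for the two phases which are complementary up to a critical set. They pointed out that control of this set could rule out singular continuous spectrum, and they proposed hyperbolic graphs with loops and the Poincar\'e disk as further cases. Aggarwal-Lopatto \cite{AL} determined the mobility edges on trees of large degree for a class of unbounded potentials.

For hyperbolic lattices there is numerical evidence of a transition \cite{CMB}. Becker-Oltman \cite{BO} recently proved purely absolutely continuous spectrum on a set of energies of positive measure for a hyperbolic square lattice at weak disorder. For uniform potentials, the preprints \cite{OpenAI} give an absolutely continuous interval on $\mathbb Z^d$, $d\geq3$, at weak disorder, and complete localization on $\mathbb Z^2$. The results just listed that determine the spectral type do so by identifying the phase in some range of parameters or on a particular graph. Theorem \ref{thm:graph} does not identify the phase, and it holds across the transition. In this respect it resembles the theorem of Benjamini-Lyons-Peres-Schramm \cite{BLPS} that critical percolation on a nonamenable group has no infinite cluster.

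The argument also works for the continuum Laplacian. Let $\Gamma$ act freely, properly and cocompactly by isometries on a connected Riemannian manifold $M$. Let $\rho$ be the distance to a fixed point, and choose $b>0$ with $e^{-b\rho}\in L^2(M)$. On $\HH^n$ one may take $b=n/2$. Partition $M$ into cells $D_x$, $x\in X$, which $\Gamma$ permutes freely with finitely many orbits, and put $\varphi_x=|D_x|^{-1/2}1_{D_x}$. We assume that the cells have diameter at most $h$ and satisfy
\begin{equation}\label{eq:cell}
\|f\|^2_{L^2(D_x)}\leq|\langle f,\varphi_x\rangle|^2+h^2\|\nabla f\|^2_{L^2(D_x)} .
\end{equation}
Fine periodic triangulations provide such cells with $h$ arbitrarily small.

\begin{theorem}\label{thm:manifold}
Suppose that $\Gamma$ is nonamenable and exact, that $h\leq1/(6b)$, and that the $\varrho_x$ have compact support. Then almost surely the operator
\begin{equation}\label{eq:general}
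H_\omega=\Delta+\sum_{x\in X}\omega_x\langle\,\cdot\,,\varphi_x\rangle\varphi_x
\end{equation}
on $L^2(M)$ has no singular continuous spectrum in $(-\infty,h^{-2}/6)$.
\end{theorem}

The energy range does not depend on the size of the potential. We use that each $\omega_x$ enters with rank one, so the multiplication operator $\sum\omega_x1_{D_x}$ is not covered. Neither is any amenable group.

The proof rests on two non-Euclidean features of the resolvent. Both come from Kesten's spectral gap, which plays the part that the Kunze-Stein phenomenon plays in \eqref{eq:chen}. First, the $\ell^2$ norm of a column of the resolvent has a \emph{nonrandom} order of magnitude as the spectral parameter approaches the real axis. Second, columns at suitable distant sites are nearly orthogonal.

The first feature normalizes the generalized eigenfunctions of the singular spectrum. The normalization is measurable, so it is almost determined by the potential near the point of observation. Now vary the potential at two sites in such a way that the eigenfunction survives. If the eigenfunction is not square summable, we can observe it very far from these sites. Its value there is linear in the parameter of the variation, and so vanishes for some value of that parameter. By the second feature, the normalization does not vanish. This is the contradiction, and the following diagram records its ingredients.
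$$\begin{array}{ccc}
\mbox{Nonamenability}&&\mbox{Exactness}\\ \Downarrow&&\Downarrow\\
\mbox{Normalization of eigenfunctions}&&\mbox{Averaging along eigenfunctions}\\
\searrow&&\swarrow\\
\multicolumn{3}{c}{\mbox{Generalized eigenfunctions of the singular spectrum lie in }\ell^2}
\end{array}$$

Tuning single couplings to resonance is an idea of Simon-Wolff \cite{SW} and Aizenman-Warzel \cite{AW}. The last step adapts Hopf's argument from ergodic theory, with averaging operators similar to those of Bj\"orklund-Kosloff-Vaes \cite{BKV}. Exactness plays a related role in Fr\k{a}czyk's work on sparse factors of i.i.d.\ processes \cite{Fraczyk}.

Section 2 describes the dependence of the resolvent on two couplings and states the main proposition. Section 3 treats typical potentials, and Section 4 treats resonant ones and proves that proposition. The theorems are deduced in Section 5. The appendix contains the facts about groups that we use.

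\section{Resolvent and resonant measures}

We treat both models in the form \eqref{eq:general}, with $\varphi_x=\delta_x$ on a graph. Write $(\Omega,\PP)$ for the probability space of sequences $\omega$, and set
$$G(x,y;z)=\langle(H_\omega-z)^{-1}\varphi_y,\varphi_x\rangle,\qquad \Im z>0 .$$
This kernel is symmetric and its columns belong to $\ell^2(X)$. The shifts $(T_\gamma\omega)_x=\omega_{\gamma x}$ preserve $\PP$, and $G_{T_\gamma\omega}(x,y;z)=G_\omega(\gamma x,\gamma y;z)$.

\begin{lemma}\label{lem:boundary}
For almost every $E\in\RR$, the following holds almost surely. All limits $G(x,y)=G(x,y;E+i0)$ exist and are finite and nonzero, and $G(x,x)G(y,y)\neq G(x,y)^2$ for $x\neq y$.
\end{lemma}

\begin{proof}
The functions in question are of bounded type in the upper half plane. Each therefore has finite nonzero boundary values almost everywhere, unless it vanishes identically. The determinant does not vanish, since the $2\times2$ matrix has positive definite imaginary part. By Fubini's theorem it remains to show that $G(x,y;\cdot)\not\equiv0$ almost surely.

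The kernel of $(\Delta+1)^{-1}$ is positive. So there is a nonreal $z_0$ for which $f(\omega)=G(x,y;z_0)$ satisfies $f(0)\neq0$. The function $f$ is rational in any finite set $\Lambda$ of the variables. Hence, almost surely on $\{f=0\}$, it still vanishes when the $\omega_w$, $w\in\Lambda$, are replaced by $0$. As $\Lambda\uparrow X$, the resulting operators converge to $\Delta$ in the strong resolvent sense. Since $f(0)\neq0$, we get $\PP(f=0)=0$.
\end{proof}

We fix such an $E$ until the end of Section 4. A superscript $\eta$ denotes evaluation at $E+i\eta$, and its absence denotes the limit $\eta\downarrow0$.

Let $\Lambda\subset X$ be finite, let $G_\Lambda$ be the restriction of $G$ to $\Lambda\times\Lambda$, and let $G_\circ$ be the kernel obtained by setting $\omega_\Lambda=0$. The resolvent identity gives
$$G^\eta_\circ(\cdot,\Lambda)=G^\eta(\cdot,\Lambda)\big(1+\operatorname{diag}(\omega_\Lambda)G^\eta_{\circ,\Lambda}\big).$$
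Consequently neither
$$\Sigma^\eta_\Lambda=\operatorname{diag}(\omega_\Lambda)-(G^\eta_\Lambda)^{-1}\quad\mbox{nor}\quad G^\eta(\cdot,\Lambda)(G^\eta_\Lambda)^{-1}$$
depends on $\omega_\Lambda$. The matrix $\Sigma_\Lambda^\eta$ is symmetric and $\Im\Sigma^\eta_\Lambda\geq0$. For one site this says that
$$\Sigma_x^\eta=\omega_x-\frac1{G^\eta(x,x)},\qquad \tau_x^\eta=\frac{G^\eta(\cdot,x)}{G^\eta(x,x)}\in\ell^2(X)$$
do not depend on $\omega_x$. We denote the pointwise limit of $\tau_x^\eta$ by $\psi_x$.

For a pair $\Lambda=\{x,y\}$, let $\zeta=(\omega_w)_{w\neq x,y}$ and write
$$\Sigma^\eta_\Lambda=\begin{pmatrix}\sigma^\eta_x&\kappa^\eta\\ \kappa^\eta&\sigma^\eta_y\end{pmatrix},\qquad U^\eta=G^\eta(\cdot,\Lambda)(G^\eta_\Lambda)^{-1}:\CC^2\to\ell^2(X).$$
Both are functions of $\zeta$. Inverting a $2\times2$ matrix, we find
\begin{equation}\label{eq:pair}
\begin{aligned}
\tau^\eta_x&=U^\eta(1,t^\eta),& t^\eta&=\kappa^\eta/(\omega_y-\sigma^\eta_y),&\Sigma^\eta_x&=\sigma^\eta_x+\kappa^\eta t^\eta,\\
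\tau^\eta_y&=U^\eta(s^\eta,1),& s^\eta&=\kappa^\eta/(\omega_x-\sigma^\eta_x),&\Sigma^\eta_y&=\sigma^\eta_y+\kappa^\eta s^\eta .
\end{aligned}
\end{equation}
By Lemma \ref{lem:boundary}, for almost every $\zeta$ the entries of $\Sigma^\eta_\Lambda$ and $U^\eta$ converge, and $\kappa=G(x,y)/\det G_\Lambda\neq0$. Thus \eqref{eq:pair} passes to the limit for \emph{every} $\omega_x\neq\sigma_x$ and $\omega_y\neq\sigma_y$. Note that $t=\psi_x(y)$ and $s=\psi_y(x)$.

Choose the version of $\varrho_x$ so that every point of $S_x=\{\varrho_x>0\}$ is a density point of $S_x$. Extend it by zero to $\CC\setminus\RR$. The \emph{resonant measure} $\nu_x$ on $\Omega$ is defined by
$$\int f\,d\nu_x=\EE\big[\varrho_x(\Sigma_x)\,f(\omega\mbox{ with $\omega_x$ replaced by }\Sigma_x)\big].$$
It is finite. On events that do not involve $\omega_x$, it is dominated by $\|\varrho_x\|_\infty\PP$.

\begin{lemma}\label{lem:hyperbola}
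Let $\Lambda=\{x,y\}$. The events $\{\Sigma_x\in\RR\}$ and $\{\Sigma_\Lambda\mbox{ is real}\}$ agree almost surely. Given $\zeta$ with $\Sigma_\Lambda$ real, both $\nu_x$ and $\nu_y$ are carried by the hyperbola
\begin{equation}\label{eq:hyperbola}
\omega_x=\sigma_x+\kappa t,\qquad\omega_y=\sigma_y+\kappa/t,\qquad t\in\RR\setminus\{0\},
\end{equation}
on which $s=1/t$. Their densities there are $q(t)$ and $t^2q(t)$, where
$$q(t)=|\kappa|\,t^{-2}\varrho_x(\sigma_x+\kappa t)\,\varrho_y(\sigma_y+\kappa/t).$$
In particular $\nu_y=|\psi_x(y)|^2\nu_x$. Moreover, $\nu_x$-almost everywhere, $\psi_x$ is real and nowhere zero, and $\psi_y=\psi_x/\psi_x(y)$.
\end{lemma}

\begin{proof}
The vector $a=(1,t)$ satisfies $(\operatorname{diag}(\omega_\Lambda)-\Sigma_\Lambda)a=(\omega_x-\Sigma_x,0)$. Hence $\Im\Sigma_x=\langle(\Im\Sigma_\Lambda)a,a\rangle$. If $\Im\Sigma_\Lambda\neq0$, this vanishes for at most one $t$, and so for at most one $\omega_y$. This proves the first claim.

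If $\Sigma_\Lambda$ is real, then by \eqref{eq:pair} each of the equations $\omega_x=\Sigma_x$ and $\omega_y=\Sigma_y$ describes \eqref{eq:hyperbola}. The densities come from $|d\omega_y|=|\kappa|t^{-2}dt$ and $|d\omega_x|=|\kappa|\,dt$. The remaining claims follow from \eqref{eq:pair}, since $y$ is arbitrary.
\end{proof}

All the results of the introduction will follow from the next statement.

\begin{proposition}\label{prop:main}
For every $x$, we have $\psi_x\in\ell^2(X)$ almost surely on the event $\{\Sigma_x\in S_x\}$. Equivalently, this holds $\nu_x$-almost everywhere.
\end{proposition}

\section{Resolvent estimates away from resonance}

In this section we work under $\PP$. Fix a site $o$ and identify $\gamma\in\Gamma$ with $\gamma o$. Let $m_\eta$ be a median of $\|\tau^\eta_o\|$, and write $\hat\tau^\eta_x=\tau^\eta_x/\|\tau^\eta_x\|$. We call a family of random variables $f_\eta$ \emph{tight} if $\limsup_{\eta\to0}\PP(|f_\eta|>K)\to0$ as $K\to\infty$.

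\begin{lemma}\label{lem:tight}
For every pair $\{x,y\}$, the family $\log(\|\tau^\eta_x\|/\|U^\eta\|)$ is tight. So is the family $\log(\|\tau_o^\eta\|/m_\eta)$.
\end{lemma}

\begin{proof}
We have $\|\tau_x^\eta\|\leq\|U^\eta\|\,|(1,t^\eta)|$, and $t^\eta\to t$. For the lower bound, choose a unit vector $\mathbf e\in\CC^2$, depending only on $\zeta$ and $\eta$, such that $\|U^\eta a\|\geq\|U^\eta\|\,|\mathbf e\cdot a|$ for all $a$. Given $\zeta$, the variable $t=\kappa/(\omega_y-\sigma_y)$ has no atoms. By compactness of the unit sphere,
$$\sup_{|\mathbf e|=1}\PP\big(|\mathbf e\cdot(1,t)|<\epsilon\,\big|\,\zeta\big)\to0\quad\mbox{as }\epsilon\to0 .$$
The first claim follows by dominated convergence.

Put $f_\eta=\log(\|\tau^\eta_o\|/m_\eta)$. By the first claim, $f_\eta\circ T_\gamma-f_\eta=\log(\|\tau^\eta_\gamma\|/\|\tau^\eta_o\|)$ is tight for every $\gamma$. The function $g=\min\{f_\eta^\pm/K,1\}$ vanishes with probability at least $1/2$. Thus Lemma \ref{lem:gap} in the appendix gives
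$$\tfrac12\PP(\pm f_\eta\geq K)\leq\operatorname{Var}g\leq C\sum_{\gamma\in R}\EE\min\big\{|f_\eta\circ T_\gamma-f_\eta|/K,\,1\big\}^2,$$
where $R$ is a finite generating set. The right hand side tends to zero when $\eta\to0$ and then $K\to\infty$.
\end{proof}

\begin{lemma}\label{lem:decay}
For the pair $\{o,x\}$, the quantities $t$, $s$ and $\kappa$ tend to zero in probability as $x\to\infty$ in $\Gamma o$.
\end{lemma}

\begin{proof}
Let $G'$ be obtained by replacing $\omega_x$ with an independent copy $\omega_x'$. The random variable $G(o,o)$ can be approximated in probability by functions of finitely many coordinates. Hence $G(o,o)-G'(o,o)\to0$ in probability. The resolvent identity and the independence of $\psi_x$ from $\omega_x$ give
$$G(o,x)^2=\frac{\big(G(o,o)-G'(o,o)\big)\,G(x,x)}{(\omega'_x-\omega_x)\,G'(x,x)} .$$
The variables $G(x,x)$, $G'(x,x)$ and $\omega_x'-\omega_x$ are finite and nonzero, and their laws do not depend on $x$. So $G(o,x)\to0$ in probability. Now use $t=G(o,x)/G(o,o)$, $s=G(o,x)/G(x,x)$ and $\kappa=G(o,x)/\det G_\Lambda$.
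\end{proof}

The main estimate of this section says that $U^\eta/m_\eta$ is well conditioned.

\begin{proposition}\label{prop:channels}
For every $\epsilon>0$ there is $K\geq1$ with the following property. For infinitely many $x\in\Gamma o$, there is a sequence $\eta_j\downarrow0$ along which the operator $U^\eta$ of the pair $\{o,x\}$ satisfies
\begin{equation}\label{eq:channels}
K^{-1}m_\eta|a|\leq\|U^\eta a\|\leq Km_\eta|a|\qquad\mbox{for all }a\in\CC^2
\end{equation}
with probability at least $1-\epsilon$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:tight} there is $K_0\geq1$ such that, for small $\eta$, we have $\|\tau_o^\eta\|/m_\eta\in[K_0^{-1},K_0]$ with probability at least $1-\epsilon/4$. By stationarity the same is true of $\tau^\eta_x$. Let $F\subset\Gamma$ be any finite set containing $o$ which is large enough for Lemma \ref{lem:decay} to give $\PP(|t|,|s|<1/2)>1-\epsilon/4$ for $x\notin F$.

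The function $u(y)=(\EE|\hat\tau_o^\eta(y)|^2)^{1/2}$ is a unit vector in $\ell^2(X)$. By Cauchy-Schwarz and stationarity,
$$\EE|\langle\hat\tau^\eta_o,\hat\tau^\eta_\gamma\rangle|\leq\sum_yu(y)u(\gamma^{-1}y).$$
Let $p_k$ be the law of the simple random walk on $\Gamma$ after $k$ steps. The space $\ell^2(X)$ is a multiple of the regular representation. So, with the constant $r<1$ of the appendix,
$$\sum_\gamma p_k(\gamma)\,\EE|\langle\hat\tau^\eta_o,\hat\tau^\eta_\gamma\rangle|\leq r^k,\qquad p_k(F)\leq|F|r^k .$$
Fix $k$ large. For each $\eta$, some $x\in\operatorname{supp}p_k\setminus F$ then satisfies $\PP(|\langle\hat\tau^\eta_o,\hat\tau^\eta_x\rangle|>1/2)\leq\epsilon/4$. The support is finite, so one $x$ works along a sequence $\eta_j\downarrow0$.

For large $j$, all these bounds hold together with probability at least $1-\epsilon$, with $t^\eta,s^\eta$ in place of $t,s$. The map $a\mapsto a_1\tau^\eta_o+a_2\tau^\eta_x$ then has singular values between $m_\eta/(\sqrt2K_0)$ and $\sqrt{3/2}\,K_0m_\eta$. By \eqref{eq:pair}, it is the product of $U^\eta$ with a matrix whose singular values lie in $[1/2,3/2]$. This gives \eqref{eq:channels} with $K=3K_0$.
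\end{proof}

\section{Resolvent estimates at resonance}

We now suppose that Proposition \ref{prop:main} fails. There are finitely many orbits, and by Lemma \ref{lem:hyperbola} the measures $\nu_x$ are equivalent and the $\psi_x$ are proportional. So we can choose the site $o$ such that
$$Y=\Big\{\sum_{\gamma\in\Gamma}|\psi_o(\gamma)|^2=\infty\Big\}$$
has positive $\nu_o$-measure. Let $\nu$ be the restriction of $\nu_o$ to $Y$, and write $\psi=\psi_o$. Lemma \ref{lem:hyperbola} and covariance give, for $f\geq0$ and $\gamma,v\in\Gamma$,
\begin{equation}\label{eq:transport}
\psi(v;T_\gamma\omega)=\frac{\psi(\gamma v;\omega)}{\psi(\gamma;\omega)},\qquad\int f(T_\gamma\omega)\,|\psi(\gamma)|^2\,d\nu=\int f\,d\nu .
\end{equation}
On the hyperbola \eqref{eq:hyperbola} we write $t=\tan\vartheta$ with $|\vartheta|<\pi/2$. Sets of angles are measured by the probability measure $d\vartheta/\pi$.

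\subsection*{Normalizing the eigenfunction}

\begin{proposition}\label{prop:gauge}
There are a measurable function $\Theta$ on $\Omega$, a pair $\Lambda=\{o,x\}$, constants $K\geq1$ and $q_0>0$, and a set $Z$ of values of $\zeta$ with $\PP(Z)>0$, such that the following hold with $\delta=1/(13K^2)$.
\begin{enumerate}
\item[(a)] $\nu$-almost everywhere, $0<\Theta<\infty$ and $\Theta(T_\gamma\omega)=\Theta(\omega)/|\psi(\gamma)|$ for all $\gamma\in\Gamma$.
\item[(b)] For $\zeta\in Z$, the matrix $\Sigma_\Lambda$ is real, and $K^{-1}\leq\Theta\cos\vartheta\leq K$ on the hyperbola.
\item[(c)] For $\zeta\in Z$, the density of $\nu$ with respect to $d\vartheta/\pi$ is at least $q_0$ outside a set of angles of measure at most $\delta/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first choose the pair. The event $A=Y\cap\{\Sigma_o\in S_o\}$ has probability $p>0$. Take $K$ from Proposition \ref{prop:channels} with $\epsilon=p^2/8$. By mixing, $\PP(A\cap T_x^{-1}A)\to p^2$ as $x\to\infty$ in $\Gamma o$.

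Consider a typical $\omega\in A\cap T_x^{-1}A$, and let $t_0,s_0$ be its values of $t,s$. The matrix $\Sigma_\Lambda$ is real. Since $U(1,t_0)\notin\ell^2(\Gamma o)$, all but at most one point of the hyperbola belongs to $Y$. By \eqref{eq:pair}, the hyperbola is given by
$$t\mapsto\big(\Sigma_o+\kappa(t-t_0),\ \Sigma_x+\kappa(1/t-s_0)\big).$$
The measure $d\vartheta=dt/(1+t^2)$ is invariant under $t\mapsto1/t$. It changes by a bounded factor under translations of size at most $1$. So, when $|t_0|,|s_0|\leq1$, the angular measure of $\{q=0\}$ is at most a constant times the sum of the Poisson integrals of $1_{\RR\setminus S_o}$ at $\Sigma_o+i|\kappa|$ and at $\Sigma_x+i|\kappa|$.

Both $\Sigma_o$ and $\Sigma_x$ are density points of $S_o$, and the law of $\Sigma_x$ does not depend on $x$. By Lemma \ref{lem:decay}, these integrals tend to zero in probability on $A\cap T_x^{-1}A$. Hence for all distant $x$ there is a set $Z_1$ of values of $\zeta$, with $\PP(Z_1)\geq p^2/2$, on which $\Sigma_\Lambda$ is real and the density of $\nu$ vanishes on a set of angles of measure less than $\delta/4$. Fix such an $x$ and a sequence $\eta_j$ for which Proposition \ref{prop:channels} holds.

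Next we construct $\Theta$. Consider the following countably many families of events, each indexed by $\eta$:
\begin{itemize}
\item the event \eqref{eq:channels};
\item the events $\{\|\tau^\eta_o\|>km_\eta\}$ and $\{\|\tau^\eta_o\|<m_\eta/k\}$, for $k\in\mathbb N$;
\item the events $\{\|U^\eta\|>km_\eta\}$ for the pair $\{o,\gamma\}$, for $k\in\mathbb N$ and $\gamma\neq o$.
\end{itemize}
Apply weak compactness and Mazur's lemma to their indicators, in a weighted direct sum of copies of $L^2(\PP)$, and pass to a subsequence. We obtain finitely supported probability measures $\lambda_n$ on $\{\eta_j:j\geq n\}$ such that, for each family, $\lambda_n\{\eta:\mbox{the event occurs}\}$ converges almost surely. Call the limit the \emph{frequency} of the family.

In the last two items, the frequencies decrease in $k$, and their expectations tend to zero by Lemma \ref{lem:tight}. So they tend to zero almost surely as $k\to\infty$.

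For a family of vectors $f^\eta\in\ell^2(X)$, define
$$N(f^\eta)=\inf\Big\{\theta>0:\ \limsup_{n\to\infty}\lambda_n\{\eta:\|f^\eta\|>\theta m_\eta\}\leq\tfrac12\Big\},$$
and put $\Theta=N(\tau^\eta_o)$. The functional $N$ is absolutely homogeneous. The function $\Theta$ does not involve $\omega_o$, and $0<\Theta<\infty$ almost surely by the second item. The same then holds $\nu$-almost everywhere.

For almost every $\zeta$ belonging to a pair $\{o,\gamma\}$, we claim that
\begin{equation}\label{eq:continuity}
a^\eta\to a\ \mbox{ in }\CC^2\quad\Longrightarrow\quad N(U^\eta a^\eta)=N(U^\eta a).
\end{equation}
Indeed, for fixed $k$ and $\theta'>\theta$ and for small $\eta$, the inequality $\|U^\eta a^\eta\|>\theta'm_\eta$ implies $\|U^\eta a\|>\theta m_\eta$ or $\|U^\eta\|>km_\eta$. Letting $k\to\infty$ gives one inequality in \eqref{eq:continuity}, and the other is symmetric. On the hyperbola, \eqref{eq:pair} and \eqref{eq:continuity} give
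$$\Theta(\omega)=N\big(U^\eta(1,t)\big),\qquad\Theta(T_\gamma\omega)=N(\tau^\eta_\gamma)=N\big(U^\eta(1/t,1)\big).$$
As $t=\psi(\gamma)$, this proves (a).

The frequency of \eqref{eq:channels} has expectation at least $1-\epsilon$. It therefore exceeds $1/2$ outside a set of probability at most $2\epsilon=p^2/4$. When it does, $K^{-1}|a|\leq N(U^\eta a)\leq K|a|$ for all $a$. Thus (b) holds on a subset of $Z_1$ of positive probability. Shrinking this subset, we find $q_0$ and $Z$ for which (c) holds too.
\end{proof}

\subsection*{Averaging along the eigenfunction}

We need a way to move from $o$ to a distant site while preserving $\nu$. The finite sets over which we average must not be too sensitive to $\vartheta$. We obtain them from the probability measures $\mu_y^\eta=|\hat\tau^\eta_y|^2$ on $X$. The following lemma is closely related to the simplicity of the singular spectrum \cite{JL2}.

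\begin{lemma}\label{lem:reiter}
For every $\gamma\in\Gamma$, we have $\|\mu^\eta_o-\mu^\eta_\gamma\|_{\ell^1}\to0$ in $\nu$-measure as $\eta\to0$.
\end{lemma}

\begin{proof}
Let $\gamma\neq o$. For the pair $\{o,\gamma\}$, \eqref{eq:pair} gives $\tau_o^\eta-t^\eta\tau^\eta_\gamma=(1-t^\eta s^\eta)U^\eta(1,0)$. On the hyperbola, $t^\eta s^\eta\to1$. The ratio $\|U^\eta\|/\|\tau_o^\eta\|$ is tight under $\PP$ and does not involve $\omega_o$, so it is tight under $\nu$. Hence $\hat\tau^\eta_o$ and $\hat\tau^\eta_\gamma$ agree up to a phase and an error that tends to zero in $\nu$-measure.
\end{proof}

Fix representatives of the orbits in $X$. For $c\in X$, let $g_c\in\Gamma$ be the element carrying one of them to $c$, so that $g_{\gamma c}=\gamma g_c$. Given a random partition $\mathcal P$ of $\Gamma$ into finite sets, define a finite measure $\QQ_\eta$ by the following steps:
\begin{enumerate}
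\item take $\omega$ according to $\nu$, and $\mathcal P$ independently;
\item take $c\in X$ according to $\mu_o^\eta$, and let $Q$ be the piece of $g_c\mathcal P$ containing $o$;
\item take $v\in Q$ with probability $|\psi(v)|^2/\sum_{w\in Q}|\psi(w)|^2$.
\end{enumerate}
The point of this construction is that $Q$ is determined by $c$ and $\mathcal P$ alone.

\begin{proposition}\label{prop:average}
For every finite $F_0\subset\Gamma$ and $\epsilon>0$, one can choose $\mathcal P$ such that for all measurable $B\subset\Omega$,
$$\limsup_{\eta\to0}\QQ_\eta\big(v\in F_0\mbox{ or }T_v\omega\in B\big)\leq\nu(B)+\epsilon .$$
\end{proposition}

\begin{proof}
Take $\mathcal P$ and $L$ from Lemma \ref{lem:partition}, for a finite set $F\supset F_0\cup\{o\}$ and a number $\epsilon'>0$. For every $c$, the piece $Q$ contains $F$ with probability at least $1-\epsilon'$. Therefore
$$\QQ_\eta(v\in F_0)\leq\epsilon'\nu(\Omega)+\int\frac{\sum_{F_0}|\psi|^2}{\sum_F|\psi|^2}\,d\nu .$$
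Since $\nu$ is carried by $Y$, this is less than $\epsilon$ for $F$ large and $\epsilon'$ small.

Let $P^c_\omega(\gamma,v)$ be the probability, averaged over $\mathcal P$, of choosing $v$ from the piece of $g_c\mathcal P$ containing $\gamma$, with weights $|\psi|^2$. Then $P^c_\omega(o,v)=0$ for $v\notin L$. By definition and by \eqref{eq:transport},
$$P^c_\omega(o,v)=|\psi(v)|^2P^c_\omega(v,o),\qquad P^{vc}_\omega(v,o)=P^c_{T_v\omega}(o,v^{-1}).$$
Also $\mu^\eta_v(vc;\omega)=\mu^\eta_o(c;T_v\omega)$. We use Lemma \ref{lem:reiter} for the finitely many $v\in L$, and then \eqref{eq:transport}, to obtain
\begin{align*}
\QQ_\eta(T_v\omega\in B)&=\sum_v\int1_B(T_v\omega)\sum_c\mu^\eta_o(c)P^c_\omega(o,v)\,d\nu\\
&=\sum_v\int1_B(T_v\omega)\,|\psi(v)|^2\sum_c\mu^\eta_v(c)P^c_\omega(v,o)\,d\nu+o(1)\\
&=\int1_B(\omega)\sum_c\mu^\eta_o(c)\sum_vP^c_\omega(o,v^{-1})\,d\nu+o(1).
\end{align*}
The last expression is $\nu(B)+o(1)$.
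\end{proof}

\subsection*{The contradiction}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Take $\Theta,x,K,q_0,Z,\delta$ from Proposition \ref{prop:gauge}, and let $\epsilon>0$. As $\nu$ is finite, there are a finite set $W\subset X$ and a positive function $\Theta_W$ of $(\omega_w)_{w\in W}$ such that
$$B=\{\Theta/\Theta_W\notin[1/2,2]\}\quad\mbox{satisfies}\quad\nu(B)<\epsilon .$$
The set $F_0=\{v\in\Gamma:vW\cap\{o,x\}\neq\emptyset\}$ is finite. Call $(\omega,v)$ \emph{bad} if $v\in F_0$ or $T_v\omega\in B$. Proposition \ref{prop:average} provides $\mathcal P$ with
\begin{equation}\label{eq:upper}
\limsup_{\eta\to0}\QQ_\eta(\mathrm{bad})\leq2\epsilon .
\end{equation}
We shall prove a positive lower bound which does not depend on $\epsilon$.

Fix a typical $\zeta\in Z$ for the pair $\{o,x\}$. Put
$$a=(\cos\vartheta,\sin\vartheta),\qquad a^\eta=(1,t^\eta)/|(1,t^\eta)| ,$$
so that $a^\eta\to a$ for each $\vartheta\neq0$. Write $U^\eta(c)$ and $U(v)$ for the rows of $U^\eta$ and of its limit, which are vectors in $\CC^2$. By Lemma \ref{lem:hyperbola}, $\psi(v)=U(v)\cdot(1,t)$ is real and nonzero for a set of $t$ of positive measure. Hence $U(v)=|U(v)|\,\mathbf f_v$ with a \emph{real} unit vector $\mathbf f_v$. For $0\leq u\leq1$, the set $\{|\mathbf f_v\cdot a|<u\}$ has angular measure $(2/\pi)\arcsin u$, which lies in $[2u/\pi,u]$.

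We claim that, for every $v$, the bad angles have measure at least $\delta$. Here we count as bad the angles at which Proposition \ref{prop:gauge}(a) fails, since they are $\nu$-null. The claim is clear for $v\in F_0$. For $v\notin F_0$, the number $\Theta_W(T_v\omega)$ does not depend on $\vartheta$, while
$$\Theta(T_v\omega)=\frac{\Theta(\omega)\cos\vartheta}{|U(v)|\,|\mathbf f_v\cdot a|}.$$
By Proposition \ref{prop:gauge}(b), every angle that is not bad satisfies $|\mathbf f_v\cdot a|\in[u,4K^2u]$, for a number $u=u(\zeta,v)$. If $u\leq1/(8K^2)$, all angles with $|\mathbf f_v\cdot a|>1/2$ are bad, and they have measure $2/3$. Otherwise all angles with $|\mathbf f_v\cdot a|<1/(8K^2)$ are bad, and they have measure at least $1/(4\pi K^2)\geq\delta$. This proves the claim.

It remains to see that the choice of $c$ and $v$ cannot avoid these angles. Define probability measures which do not depend on $\vartheta$ by
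$$\mu^*(c)=\frac{|U^\eta(c)|^2}{\sum_{c'\in X}|U^\eta(c')|^2},\qquad p^*(v)=\frac{|U(v)|^2}{\sum_{w\in Q}|U(w)|^2}\quad(v\in Q).$$
Write $U^\eta(c)=|U^\eta(c)|\,\mathbf e_c$ with a unit vector $\mathbf e_c\in\CC^2$. By Cauchy-Schwarz in the denominators,
\begin{equation}\label{eq:weights}
\mu^\eta_o(c)\geq|\mathbf e_c\cdot a^\eta|^2\mu^*(c),\qquad\frac{|\psi(v)|^2}{\sum_{w\in Q}|\psi(w)|^2}\geq|\mathbf f_v\cdot a|^2p^*(v).
\end{equation}
Let $\beta=\delta/16$. For fixed $c$, $\mathcal P$ and $v$, discard the following angles:
\begin{itemize}
\item those where the density of $\nu$ is less than $q_0$, of measure at most $\delta/4$;
\item those with $|\mathbf f_v\cdot a|<\beta$, of measure at most $\beta$;
\item those with $|\mathbf e_c\cdot a|<2\beta$, of measure at most $3\beta$, because the real or the imaginary part of $\mathbf e_c$ has length at least $2^{-1/2}$;
\item those with $|a^\eta-a|>\beta$, whose measure $r_\eta(\zeta)$ tends to zero as $\eta\to0$.
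\end{itemize}
A set of bad angles of measure at least $\delta/2-r_\eta(\zeta)$ remains. On it, the product of the density of $\nu$ and the two weights in \eqref{eq:weights} is at least $q_0\beta^4\mu^*(c)p^*(v)$.

We integrate in $\vartheta$, sum over $v\in Q$ and $c\in X$, and then integrate in $\mathcal P$ and $\zeta\in Z$. This gives
$$\liminf_{\eta\to0}\QQ_\eta(\mathrm{bad})\geq\tfrac12\PP(Z)\,q_0\,\beta^4\delta .$$
The right hand side is positive and independent of $\epsilon$, which contradicts \eqref{eq:upper}.
\end{proof}

\section{The spectral type of Schr\"odinger operators with random potentials}

Fix $x$, and let $\mathfrak m_x$ be the spectral measure of $\varphi_x$ for $H_\omega$. Its Borel transform is $1/(\omega_x-\Sigma_x(z))$. We use two standard facts about rank one perturbations \cite{SW}.
\begin{itemize}
\item The singular part of $\mathfrak m_x$ is carried by $\{E:\Sigma_x(E+i0)=\omega_x\}$.
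\item If a Lebesgue null set $\mathcal N$ does not depend on $\omega_x$, then $\mathfrak m_x(\mathcal N)=0$ for almost every $\omega_x$.
\end{itemize}
By Proposition \ref{prop:main} and Fubini's theorem, for almost every $(\omega_y)_{y\neq x}$ there is such a set $\mathcal N$ with the following property. If $E\notin\mathcal N$ and $\Sigma_x(E+i0)\in S_x$, then $\psi_x$ exists and belongs to $\ell^2(X)$. Since $\omega_x\in S_x$ almost surely, we conclude that almost surely
\begin{equation}\label{eq:carried}
\mathfrak m_x^{\mathrm{sing}}\mbox{ is carried by }\big\{E\notin\mathcal N:\ \Sigma_x(E+i0)=\omega_x,\ \psi_x\in\ell^2(X)\big\}.
\end{equation}

\subsection*{Graphs}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
We have $(H_\omega-E-i\eta)\tau^\eta_x=(\omega_x-\Sigma^\eta_x)\delta_x$. At the energies in \eqref{eq:carried}, the pointwise limit satisfies $(H_\omega-E)\psi_x=0$, with $\psi_x\in\ell^2(X)$ and $\psi_x(x)=1$. So these energies are eigenvalues, and there are only countably many of them. Hence every $\mathfrak m^{\mathrm{sing}}_x$ is atomic. The vectors $\delta_x$ span $\ell^2(X)$, and the theorem follows.
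\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:phases}]
Fix an energy as in Lemma \ref{lem:boundary}. By Lemma \ref{lem:hyperbola}, the event $\{\Sigma_x\in\RR\}$ is, up to null sets, the same for all $x$. It therefore depends on no single coordinate, and has probability $0$ or $1$ by Kolmogorov's law. Let $\mathcal A$ be the set of those energies at which this probability is $0$.

Almost surely $\Im G(x,x;E+i0)=0$ for almost every $E\notin\mathcal A$, so the absolutely continuous part is carried by $\mathcal A$. The set $\{E\in\mathcal A:\Sigma_x(E+i0)\in\RR\}$ is almost surely null and does not depend on $\omega_x$. By the two facts above, the singular part gives no mass to $\mathcal A$. Theorem \ref{thm:graph} completes the proof.
\end{proof}

\subsection*{Manifolds}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
The orthogonal complement of the cyclic subspaces of all the $\varphi_x$ is invariant under $H_\omega$. On it, \eqref{eq:cell} gives $\langle H_\omega f,f\rangle=\|\nabla f\|^2\geq h^{-2}\|f\|^2$. So it suffices to show that the energies $E<h^{-2}/6$ in \eqref{eq:carried} are eigenvalues, after a suitable enlargement of $\mathcal N$.

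The perturbation $V=H_\omega-\Delta$ is bounded from $L^2$ to $L^\infty$. By Duhamel's formula, so is $e^{-H_\omega}$. Thus $e^{-b\rho}1_I(H_\omega)$ is Hilbert-Schmidt for every bounded interval $I$.

If $H$ is self-adjoint and $A_1,A_2$ are Hilbert-Schmidt, then $A_1(H-E-i\eta)^{-1}A_2$ converges in norm for almost every $E$ \cite[Section 6.1]{Yafaev}. Consequently the functions
$$\Psi^\eta=(H_\omega-E-i\eta)^{-1}\varphi_x/G^\eta(x,x)$$
converge in $e^{b\rho}L^2(M)$ for almost every $E$. They do not depend on $\omega_x$, so we may include the exceptional energies in $\mathcal N$. At an energy in \eqref{eq:carried}, the limit $\Psi$ solves $(H_\omega-E)\Psi=0$, and $\langle\Psi,\varphi_y\rangle=\psi_x(y)$ for all $y$. In particular $\Psi\neq0$ and $\|V\Psi\|\leq\|\omega\|_\infty\|\psi_x\|$.

Let $w=\min\{1,e^{-b(\rho-\ell)}\}$, so that $w\Psi\in L^2(M)$ and $|\nabla w|\leq bw$. Pairing the equation with $w^2\Psi$, which is justified by cut-offs since $M$ is complete, yields
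$$\|w\nabla\Psi\|^2\leq(2E+4b^2)\|w\Psi\|^2+2\|\omega\|_\infty\|\psi_x\|\,\|w\Psi\| .$$
The weight varies by a factor of at most $e^{bh}$ on each cell. So \eqref{eq:cell} gives
$$\|w\Psi\|^2\leq\|\psi_x\|^2+e^{2bh}h^2\|w\nabla\Psi\|^2 .$$
Our assumptions imply $e^{2bh}h^2(2E+4b^2)\leq\frac49e^{1/3}<\frac23$. Therefore $\|w\Psi\|$ is bounded independently of $\ell$. Letting $\ell\to\infty$, we get $\Psi\in L^2(M)$, and $E$ is an eigenvalue.
\end{proof}

\appendix
\section{Nonamenable and exact groups}

In both of our settings $\Gamma$ is finitely generated. Fix a finite symmetric generating set $R$. By Kesten's theorem \cite{Kesten}, $\Gamma$ is nonamenable exactly when the average of the translations by elements of $R$ has norm $r<1$ on $\ell^2(\Gamma)$. The following consequence is well known; see \cite{JS}.

\begin{lemma}\label{lem:gap}
The action of $\Gamma$ on $(\Omega,\PP)$ is mixing, and every $g\in L^2(\PP)$ satisfies
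$$\operatorname{Var}g\leq\frac1{2|R|(1-r)}\sum_{\gamma\in R}\EE|g\circ T_\gamma-g|^2 .$$
\end{lemma}

\begin{proof}
Choose an orthonormal basis of each $L^2(\varrho_x)$ which contains the constant function and depends only on the orbit of $x$. The finite products of these functions form an orthonormal basis of $L^2(\PP)$. The group permutes the nonconstant products with finite stabilizers. Hence the functions of mean zero form a subrepresentation of a multiple of $\ell^2(\Gamma)$. Its matrix coefficients vanish at infinity, and the averaging operator has norm at most $r$ on it.
\end{proof}

A finitely generated group is exact if and only if it has Yu's property A \cite{Yu}, \cite[Chapter 5]{BrownOzawa}. This property says the following. For every finite $F\subset\Gamma$ and $\epsilon>0$, there are a finite set $L_0\subset\Gamma$ and nonempty finite sets $A_\gamma\subset\gamma L_0\times\mathbb N$ such that
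$$|A_\gamma\triangle A_{\gamma f}|\leq\epsilon\,|A_\gamma\cap A_{\gamma f}|\qquad(\gamma\in\Gamma,\ f\in F).$$
We use it in the form below, which is also standard.

\begin{lemma}\label{lem:partition}
Let $\Gamma$ be exact, $F\subset\Gamma$ finite and $\epsilon>0$. There are a finite set $L\subset\Gamma$ and a random partition $\mathcal P$ of $\Gamma$ with the following property. For every $\gamma$, the piece containing $\gamma$ is always contained in $\gamma L$, and it contains $\gamma F$ with probability at least $1-\epsilon$. Every left translate of $\mathcal P$ has the same property.
\end{lemma}

\begin{proof}
Take the sets $A_\gamma$ for $F$ and $\epsilon/|F|$. Give the points of $\Gamma\times\mathbb N$ independent uniform labels. Put $\gamma$ and $\gamma'$ in the same piece when $A_\gamma$ and $A_{\gamma'}$ have the same point of least label. This forces $\gamma'\in\gamma L$ with $L=L_0L_0^{-1}$. For $f\in F$, the elements $\gamma$ and $\gamma f$ lie in different pieces with probability $|A_\gamma\triangle A_{\gamma f}|/|A_\gamma\cup A_{\gamma f}|\leq\epsilon/|F|$. A union bound finishes the proof.
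\end{proof}

\end{document}
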